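\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pke}{\mathrm{poly}(k/\epsilon)}
\newcommand{\Fit}{\mathsf{Fit}}

\title{Linear-Time Approximation Scheme for\\ $\ell_0$ Low-Rank Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given an $n\times d$ matrix $A$ over a field and an integer $k$, the \emph{$\ell_0$ low-rank approximation} problem asks for a matrix of rank at most $k$ that differs from $A$ in as few entries as possible. We give a randomized algorithm that finds a $(1+\epsilon)$-approximate solution, of rank at most $k$, with $2^{\pke}nd$ arithmetic operations. It works over the reals, the complex numbers, and every fixed finite field. Over the reals, the previous scheme, by Cohen-Addad et al.~[SODA'24], takes $(nd)^{2^{\pke}}$ time. Over $\F_2$, the previous linear and almost-linear time schemes, by Fomin et al.~[TALG'20] and Ban et al.~[SODA'19], are doubly exponential in $k$.
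\end{abstract}

\section{Introduction}
Low-rank approximation is a basic tool for compressing and denoising data. When the error is measured by the Frobenius norm, the singular value decomposition gives an optimal solution. That solution is sensitive to outliers, since one corrupted entry can move it arbitrarily far. It also has no counterpart over a finite field.

In this paper, we measure the error by the \emph{number} of wrong entries. Given $A\in\F^{n\times d}$ and $k\geq1$, we look for a matrix $L$ of rank at most $k$ minimizing $|\{(i,j):A_{ij}\neq L_{ij}\}|$. Over the reals, this is the problem underlying robust principal component analysis~\cite{CLMW}. Over $\F_2$, it is a standard form of binary matrix factorization. The optimal value is the \emph{rigidity} of $A$ in the sense of Valiant~\cite{Val}. The problem is NP-hard already for $k=1$, over both $\R$ and $\F_2$~\cite{GV,DHJWZ}.

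For $\F_2$, approximation schemes were found independently by Ban et al.~\cite{Ban} and Fomin et al.~\cite{FGLPS}. They regard the $2^k$ vectors of the row space as cluster centers. Their running times are almost linear and linear in $nd$, respectively, with a leading factor of $(1/\epsilon)^{2^{O(k)}/\epsilon^2}$. Ban et al.\ also gave a scheme for fixed finite fields in which $\pke$ appears in the exponent of the input size. Later, Kumar et al.~\cite{KPRW} and Velingker et al.~\cite{VVWZ} obtained leading factors that are singly exponential in $k$, but over $\F_2$ their algorithms may return a matrix of rank larger than $k$.

Over the reals, the row space contains infinitely many vectors, so this reduction to clustering is not available. Bringmann et al.~\cite{BKW} gave a $(2+\epsilon)$-approximation for $k=1$ and a bicriteria approximation for general $k$. The first approximation scheme is due to Cohen-Addad et al.~\cite{CFG}, and takes $(nd)^{2^{\pke}}$ time.

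These results leave two questions which, to our knowledge, have remained open. Over the reals, can the exponent of the input size be made independent of $k$ and $\epsilon$? Over $\F_2$, can such a scheme be singly exponential in $k$ without increasing the rank? We answer both affirmatively.

\paragraph{Related work.}
Our method comes from clustering. Kumar et al.~\cite{KSS} obtained a linear-time scheme for $k$-means by alternating between sampling and pruning, and Ackermann et al.~\cite{ABS} analyzed it without the triangle inequality. For points with missing entries, Eiben et al.~\cite{Eiben} introduced centers that are only partly known and are completed over several sampling phases. Cho and Oh~\cite{CO} combined partial centers with the analysis of~\cite{ABS} to reach linear time. We carry their strategy over to low-rank approximation.

\paragraph{Our results.}
We compute, with probability at least $1/2$, a matrix of rank at most $k$ whose number of errors is at most $1+\epsilon$ times the optimum. The algorithm uses $2^{\pke}nd$ arithmetic operations over $\R$ and $\CC$, and $q^{\pke}nd$ operations over $\F_q$ (Theorem~\ref{thm:main}). Over $\R$ and $\CC$, the entries of the output are algebraic over the input entries and are represented exactly. We do not optimize the polynomial, and for $\F_2$ with $k$ fixed we do not improve the known dependence on $\epsilon$. Appendix~\ref{apd} recalls why the running time cannot be polynomial in $k$ or in $1/\epsilon$.

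\section{Preliminaries}
We write $[n]=\{1,\dots,n\}$. The rows of matrices $A$, $B$, $U$ are denoted by $a_i$, $b_i$, $u_i$. A solution is a product $UV$ with $U\in\F^{n\times k}$ and $V\in\F^{k\times d}$. Arithmetic operations and comparisons have unit cost, and we can draw from an explicitly given distribution. Throughout, $0<\epsilon<1$ and
\[
\delta=1/100,\qquad \gamma=\delta/k^2,\qquad \alpha=\epsilon/C_0,
\]
where $C_0$ is a sufficiently large absolute constant.

\paragraph{Weighted costs.}
For positive weights $w$ and a set $Q$ of indices, let $w(Q)=\sum_{i\in Q}w_i$. For a vector $y$, let $|y|_w$ be the weight of its support. Given row weights $w$ and column weights $z$, we define
\[
\cost_{w,z}(L)=\sum_{(i,j):\,A_{ij}\neq L_{ij}}w_iz_j,
\qquad
\dist_z(a,V)=\min_{u}|a-uV|_z .
\]
We omit the subscripts when all weights are one. We fix an optimal solution $U^*V^*$ of the unweighted input and let $\opt=\cost(U^*V^*)$.

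\paragraph{Strength.}
Fix $U\in\F^{n\times k}$ and row weights $w$. The \emph{strength} of $u\in\F^k$ is
\[
\lambda(u)=\min\{|Uv|_w : v\in\F^k,\ u\cdot v\neq0\},
\]
with $\lambda(0)=\infty$. Thus, a change of a column of $V$ that affects row $i$ of $UV$ affects rows of total weight at least $\lambda(u_i)$. Such quantities are familiar from the sparsification of cuts~\cite{BenK} and of linear codes~\cite{KPS}.

\begin{lemma}\label{lem:strength}
(a) For $\tau>0$, the set $\{u:\lambda(u)\geq\tau\}$ is a subspace, and the rows of $U$ outside it have total weight at most $k\tau$.

(b) If $D\subseteq[n]$ and $w(D)<\lambda(u)$, then $u$ is a linear combination of at most $k$ rows $u_i$ with $i\notin D$.
\end{lemma}
\begin{proof}
The set in (a) consists of the vectors orthogonal to $Z=\{v:|Uv|_w<\tau\}$. Choose at most $k$ vectors of $Z$ with the same span as $Z$. A row outside the subspace belongs to the support of $Uv$ for one of the chosen vectors $v$. This proves (a).

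If (b) fails, then $u$ is not in the span of the rows outside $D$. Hence some $v$ is orthogonal to all these rows and has $u\cdot v\neq0$. Then $\lambda(u)\leq|Uv|_w\leq w(D)$, a contradiction.
\end{proof}

\paragraph{Random chains.}
A \emph{random chain} of $(U,w)$ is built as follows. In step $t$, let $N_t$ be the set of rows not spanned by the pivots chosen so far. If $N_t$ is empty, we stop. Otherwise, we choose a \emph{pivot} $i_t\in N_t$ with probability proportional to its weight. The \emph{layer} $Q_t$ consists of the rows of $N_t$ spanned by $u_{i_1},\dots,u_{i_t}$. There are at most $k$ layers, they partition the nonzero rows, and they are found in $nk^{O(1)}$ time. Part (b) below is a variant of the nearest codeword approximation of Berman and Karpinski~\cite{BerK}.

\begin{lemma}\label{lem:chain}
(a) With probability at least $1-\delta$, we have $\lambda(u_i)\geq\gamma w(N_t)$ for all $t$ and all $i\in Q_t$.

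(b) Fix $y\in\F^n$, and let $\hat v$ be any solution of the equations $u_{i_t}\cdot\hat v=y_{i_t}$, one for each pivot. Then $\E|U\hat v-y|_w\leq(k+1)\min_v|Uv-y|_w$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:strength}(a), the $t$-th pivot has strength less than $\gamma w(N_t)$ with probability at most $k\gamma=\delta/k$. Suppose that this happens for no $t$. Since $N_1\supseteq N_2\supseteq\cdots$, the first $t$ pivots lie in the subspace $\{u:\lambda(u)\geq\gamma w(N_t)\}$, and so do the rows of $Q_t$. This proves (a).

For (b), the equations are solvable because the pivots are independent. Let $v^*$ attain the minimum, and let $e=y-Uv^*$ and $x=\hat v-v^*$. If $e$ vanishes at all pivots, then $Ux=0$. Otherwise, let $t$ be the first step with $e_{i_t}\neq0$. Then $x$ is orthogonal to the earlier pivots, so $|Ux|_w\leq w(N_t)$. Given the earlier pivots, $e_{i_t}\neq0$ has probability at most $|e|_w/w(N_t)$. Summing over $t$ gives $\E|Ux|_w\leq k|e|_w$, and (b) follows from the triangle inequality.
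\end{proof}

\paragraph{Decoders.}
A \emph{decoder} of size $m$ is a list of triples $(y_\ell,x_\ell,\omega_\ell)_{\ell\in[m]}$, with a \emph{target} $y_\ell\in\F^d$, a \emph{coefficient vector} $x_\ell\in\F^k$, and a weight $\omega_\ell>0$. It outputs a matrix $V\in\F^{k\times d}$ whose $j$-th column minimizes the total weight of the violated equations among
\begin{equation}\label{eq:dec}
x_\ell\cdot v=(y_\ell)_j,\qquad \ell\in[m].
\end{equation}
We choose the minimizer as follows. Let $X$ be the matrix with rows $x_\ell$. For each nonsingular square submatrix $X_{I,J}$, let $v_j^{I,J}$ be the vector supported on $J$ that satisfies the equations indexed by $I$. We include $I=J=\emptyset$, which gives the zero vector. The decoder takes the best of these vectors, breaking ties by a fixed order of the pairs $(I,J)$. This is a global minimizer, because every consistent subsystem of~\eqref{eq:dec} is solved by some $v_j^{I,J}$. The output is computed in $(2mk)^{O(k)}d$ time.

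The weights can be replaced by integers in $[m!]$ without changing the output. Indeed, the output depends only on the signs of $b\cdot\omega$ for $b\in\{-1,0,1\}^m$. Consider the polyhedron defined by $b\cdot\omega'\geq1$ whenever $b\cdot\omega>0$, and $b\cdot\omega'=0$ whenever $b\cdot\omega=0$. It contains a multiple of $\omega$ and lies in the positive orthant, so it has a vertex. By Cramer's rule, a positive multiple of this vertex lies in $[m!]^m$.

\paragraph{Sampling.}
We use the following form of the Vapnik--Chervonenkis theorem~\cite{VC,LLS}. For a set system of VC-dimension $h$ on a finite probability space, $O((h+\log(1/p))/\eta^2)$ independent draws estimate the probabilities of all sets within $\eta$, with probability at least $1-p$. The next lemma derives from it a relative error bound, with a sample size that does not depend on $n$, $d$, or the field.

\begin{lemma}\label{lem:sample}
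There is an integer $s=\pke$ with the following property. Let $A,U,w,z$ be given. Let $Q_1,\dots,Q_g$, with $g\leq2k$, be disjoint sets whose union contains every $i$ with $u_i\neq0$. Let $N_t\supseteq Q_t$ be nonempty sets such that $\lambda(u_i)\geq\gamma w(N_t)$ for all $i\in Q_t$.

For each $t$, draw $s$ indices independently from $N_t$, with probabilities proportional to $w$. For each such draw $i$ that lands in $Q_t$, put the triple $(a_i,u_i,w(N_t)/s)$ into a decoder. With probability at least $1-\delta$, its output $V$ satisfies
\[
\cost_{w,z}(UV)\leq(1+\alpha)\min_{V'}\cost_{w,z}(UV').
\]
\end{lemma}
\begin{proof}
Let $\eta=\alpha\gamma/(24k)$ and $p=\alpha\delta/9$. For $y\in\F^n$, let $|y|_{w,t}$ be the weight of $\{i\in Q_t:y_i\neq0\}$. Let $|y|_{S,t}$ be $w(N_t)/s$ times the number of draws from $N_t$ that land in this set, and let $|y|_S=\sum_t|y|_{S,t}$. We call the sample \emph{accurate for $y$} if
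\[
\bigl|\,|Uv-y|_{S,t}-|Uv-y|_{w,t}\,\bigr|\leq\eta\,w(N_t)
\quad\text{for all $t$ and all $v\in\F^k$}.
\]
For fixed $y$ and $t$, the sets $\{i\in Q_t:u_i\cdot v\neq y_i\}$ have VC-dimension at most $k+1$. This is because each index of a shattered set can be the only violated one, so the vectors $(u_i,y_i)$ of that set are linearly independent. Choose $s\geq2/\eta$ so that $s-1$ draws have error at most $\eta/2$ with probability at least $1-p/(2k)$. One further draw changes a frequency by at most $1/s$. Hence the sample is accurate for $y$ with probability at least $1-p$, \emph{even conditioned on the value of any single draw}.

We say that $x\in\F^k$ \emph{touches} $Q_t$ if $u_i\cdot x\neq0$ for some $i\in Q_t$. In this case $|Ux|_w\geq\gamma w(N_t)$. Therefore,
\begin{equation}\label{eq:touch}
\sum_{t:\ x\text{ touches }Q_t}\eta\,w(N_t)\leq\frac{2k\eta}{\gamma}|Ux|_w=\frac{\alpha}{12}|Ux|_w .
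\end{equation}

Now let $y$ be a column of $A$, let $\hat v$ be the corresponding column of $V$, and let $v^*$ minimize $|Uv-y|_w$. Put $e=y-Uv^*$, $x=\hat v-v^*$, $\mu=|e|_w$, and $\hat\mu=|U\hat v-y|_w$. By the choice of $\hat v$, we have $|U\hat v-y|_S\leq|e|_S$.

Suppose first that the sample is accurate for $y$. The vectors $U\hat v$ and $Uv^*$ agree outside the sets touched by $x$. Applying accuracy to both vectors on the touched sets and using~\eqref{eq:touch}, we get
\[
\hat\mu-\mu\leq\frac{\alpha}{6}|Ux|_w\leq\frac{\alpha}{6}(\hat\mu+\mu).
\]
Thus $\hat\mu\leq(1+\alpha/2)\mu$.

Suppose next only that the sample is accurate for the zero vector. Then~\eqref{eq:touch} gives $|Ux|_w\leq2|Ux|_S$. Also, $|Ux|_S\leq|U\hat v-y|_S+|e|_S\leq2|e|_S$. Thus $\hat\mu\leq\mu+4|e|_S$.

Let $\chi$ be the indicator that the sample is not accurate for $y$. We have shown that, if the sample is accurate for the zero vector, then every column satisfies
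\[
\hat\mu\leq(1+\alpha/2)\mu+4\chi|e|_S .
\]
The variable $|e|_S$ is a sum of nonnegative terms, each depending on one draw. Conditioning on that draw in each term gives $\E[\chi|e|_S]\leq p\,\E|e|_S\leq p\mu$. We now sum over the columns with weights $z$. By Markov's inequality, the terms $4\chi|e|_S$ add up to more than $\alpha/2$ times the minimum cost with probability at most $8p/\alpha$. The total failure probability is at most $p+8p/\alpha\leq\delta$.
\end{proof}

From now on, $s$ is as in Lemma~\ref{lem:sample} and $m=2ks$. A smaller decoder can be padded to size $m$ with zero coefficient vectors, which does not change the set of minimizers. We say that $V$ is \emph{decoded from $A$} if it is the output of a decoder of size $m$ whose targets are rows of $A$.

Let $\Fit(A,U,w)$ be the procedure that builds a random chain of $(U,w)$, samples as in Lemma~\ref{lem:sample}, and returns the output of the decoder. Lemmas~\ref{lem:chain}(a) and~\ref{lem:sample} give the following.

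\begin{corollary}\label{cor:fit}
$\Fit(A,U,w)$ takes $2^{\pke}(n+d)$ time and returns a matrix $V$ decoded from $A$. For any fixed $z$, with probability at least $1-2\delta$, we have $\cost_{w,z}(UV)\leq(1+\alpha)\min_{V'}\cost_{w,z}(UV')$.
\end{corollary}

\section{Overview of the Algorithm}
By Corollary~\ref{cor:fit}, a few rows of $A$, together with their rows in $U^*$, determine a near-optimal right factor. There are two obstacles to finding them. A layer of $U^*$ may be too small to be hit by a uniform sample of rows. Moreover, over an infinite field we cannot enumerate the coefficient vectors.

\paragraph{Sketch of Cho and Oh~\cite{CO}.}
Their algorithm clusters points with at most $\Delta$ missing entries, and maintains centers of which only some coordinates are known. If a constant fraction of the remaining points need an unknown coordinate of their center, a sample reveals such a coordinate. This happens at most $\Delta+1$ times per center. Otherwise, the algorithm takes a large group of points that can be compared with the partial centers, and removes the closer half of the group. Some removed points are \emph{stray}, in that they belong to another cluster. Their cost is charged to the farther points that remain. The choice between the two phases is first made by an oracle, which is then replaced by branching.

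\paragraph{Comparison with our algorithm.}
We treat the whole row space as one partial center, of which we know a growing number of \emph{dimensions}. So we need only $k$ sampling phases, whereas the clustering formulation in~\cite{Ban,FGLPS} has $2^k$ centers to find. Unlike the coordinates found in~\cite{CO}, our partial center is not kept in the final solution, since it is accurate only up to a factor $O(k^2)$. It serves to prune, and the samples of all phases are decoded together at the end. For this reason, stray rows need a new treatment. We move them into the partial center at negligible cost, after which a sample of them can be guessed. This settles the case of finite fields (Section~\ref{sec:finite}).

For the second obstacle, we use the rough solution found by sampling and pruning to shrink the matrix to logarithmically many rows and columns. On this small matrix, the coefficient vectors can be treated as unknowns of a polynomial system (Section~\ref{sec:general}).

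\section{For Finite Fields}\label{sec:finite}
Everything in this section holds over an arbitrary field, except for the enumeration in Theorem~\ref{thm:finite}. We set
\[
c=\frac{\alpha\delta}{8(k+1)^2},\qquad \rho=\frac{2(k+1)^2}{\delta}.
\]

\subsection{Algorithm Using the Span Oracle}
We maintain a set $R$ of remaining rows and a list of pivots $i_1,\dots,i_t$. The partial center is the row space of the matrix $C$ with rows $a_{i_1},\dots,a_{i_t}$. Row $i$ is \emph{covered} if $u_i^*$ lies in the span of $u^*_{i_1},\dots,u^*_{i_t}$. For now, we assume a \emph{span oracle} that tells which rows are covered. Each row $i$ also has an approximation $b_i$ in the row space of $C$. The procedure is given in Algorithm~\ref{alg:ideal}.

\begin{algorithm}[ht]
\DontPrintSemicolon
$R\gets[n]$; $C\gets$ the empty matrix; $b_i\gets0$ for all $i$\;
\While{$R\neq\emptyset$}{
  $N\gets$ the set of uncovered rows of $R$\;
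  \eIf{$|N|\geq c|R|$}{
    \tcp{sampling phase}
    Draw a pivot uniformly from $N$, and append its row of $A$ to $C$\;
    Draw $s$ further rows independently and uniformly from $N$, and store them\;
    Build a random chain of $C^\top$ with unit weights\;
    \ForEach{$i\in R$}{
      $b\gets$ a vector in the row space of $C$ that agrees with $a_i$ on the pivot columns of this chain\;
      \lIf{$|a_i-b|<|a_i-b_i|$}{$b_i\gets b$}
    }
  }{
    \tcp{pruning phase}
    Remove from $R$ the $\lceil|R|/2\rceil$ rows with the smallest $|a_i-b_i|$\;
  }
}
\KwRet{$C$, the stored rows, and the matrix $B$ with rows $b_i$}
\caption{\textsf{Idealized Sample-and-Prune}}\label{alg:ideal}
\end{algorithm}

Each pivot increases the dimension of the span of $u^*_{i_1},\dots,u^*_{i_t}$. Hence there are at most $k$ sampling phases, and $B$ has rank at most $k$. We store each $b_i$ by its coefficients, so $B$ is available in factored form.

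\subsection{Approximation Factor}
Let $N_t$ be the set $N$ in the $t$-th sampling phase, and let $Q_t$ be the set of rows of $N_t$ that become covered in this phase. Let $Q_0=\{i:u_i^*=0\}$. Note that $N_1\supseteq N_2\supseteq\cdots$. We call a row \emph{stray} if it is uncovered when it is removed. The other rows are partitioned by $Q_0,Q_1,\dots$.

For $i\in Q_t$, let $g_i$ be the value of $|a_i-b_i|$ at the end of the $t$-th sampling phase, or its initial value if $t=0$. From then on, $|a_i-b_i|\leq g_i$. Let $\Gamma$ be the sum of $g_i$ over all non-stray rows. We bound $\Gamma$ by a randomized form of the subset selection argument in~\cite{BKW}.

\begin{lemma}\label{lem:nonstray}
$\E\,\Gamma\leq(k+1)^2\opt$.
\end{lemma}
\begin{proof}
Let $e_i=|a_i-u_i^*V^*|$, so that $\sum_ie_i=\opt$. For $i\in Q_t$, the vector $u_i^*$ is a linear combination of $u^*_{i_1},\dots,u^*_{i_t}$. The same combination of $a_{i_1},\dots,a_{i_t}$ agrees with $a_i$ in every column where none of these rows, nor row $i$, has an error. So the distance from $a_i$ to the row space of $C$ in phase $t$ is at most
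\[
h_i=e_i+e_{i_1}+\dots+e_{i_t}.
\]
The set $Q_t$ and the numbers $h_i$ are determined before the chain of phase $t$ is drawn. By Lemma~\ref{lem:chain}(b), the conditional expectation of $g_i$ is at most $(k+1)h_i$. For $i\in Q_0$, we have $g_i=e_i=h_i$.

Since $Q_{t'}\subseteq N_t$ for $t'\geq t$, the sum of $h_i$ over the non-stray rows is at most $\opt+\sum_t|N_t|e_{i_t}$. The pivot $i_t$ is uniform in $N_t$, so each of the at most $k$ terms $|N_t|e_{i_t}$ has expectation at most $\opt$.
\end{proof}

For the stray rows, we follow the charging argument of~\cite{ABS,CO}.

\begin{lemma}\label{lem:stray}
At termination, the sum of $|a_i-b_i|$ over all stray rows is at most $8c\Gamma$.
\end{lemma}
\begin{proof}
For real $x>0$, let $g(x)$ be the $\lceil x\rceil$-th largest of the numbers $g_i$, or zero if there are fewer of them. This function is nonincreasing and has integral $\Gamma$.

Consider a pruning phase that starts with $|R|=r$ and removes a stray row. Fewer than $cr$ rows of $R$ are uncovered, so $r>1/c$. Let $\theta$ be the largest value of $|a_i-b_i|$ among the removed rows. At least $(r-1)/2-cr\geq r/4$ covered rows remain. Each of them is non-stray and has $g_i\geq|a_i-b_i|\geq\theta$. Hence $\theta\leq g(r/4)$, and the stray rows of this phase contribute at most
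\[
cr\cdot g(r/4)\leq8c\int_{r/8}^{r/4}g(x)\,dx .
\]
Every pruning phase at least halves $|R|$. So the intervals $(r/8,r/4]$ of different phases are disjoint, and the integrals add up to at most $\Gamma$.
\end{proof}

We call a run \emph{good} if both of the following hold.
\begin{enumerate}
\item[(i)] $\cost(B)\leq\rho\,\opt$.
\item[(ii)] There is a decoder of size $m$, each of whose targets is a stored row or a vector in the row space of $C$, whose output $V$ satisfies $\cost(U^*V)\leq(1+4\alpha)\opt$.
\end{enumerate}

\begin{lemma}\label{lem:good}
A run of Algorithm~\ref{alg:ideal} is good with probability at least $1-3\delta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:nonstray} and Markov's inequality, $\Gamma\leq(k+1)^2\opt/\delta$ with probability at least $1-\delta$. In this case, Lemma~\ref{lem:stray} gives $\cost(B)\leq(1+8c)\Gamma\leq\rho\,\opt$. Let $A'$ be obtained from $A$ by replacing each stray row $a_i$ with $b_i$. Then $A'$ differs from $A$ in at most $8c\Gamma\leq\alpha\,\opt$ entries.

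Let $\lambda$ denote strength with respect to $U^*$ and unit weights. The proof of Lemma~\ref{lem:chain}(a) uses only that the sets $N_t$ are nested, that $i_t$ is drawn from $N_t$ according to the weights, and that $Q_t$ is spanned by the first $t$ pivots. So with probability at least $1-\delta$, we have $\lambda(u_i^*)\geq\gamma|N_t|$ for all $t\geq1$ and $i\in Q_t$.

Fix pivots and chains for which both events hold. This fixes $A'$ and all sets $N_t$ and $Q_t$. The stored rows do not influence the run, so they remain independent and uniform in their sets $N_t$. By Lemma~\ref{lem:chain}(a), applied to the stray rows of $U^*$ alone, there is a partition of the stray rows into at most $k$ sets $Q'$ with $\lambda(u_i^*)\geq\gamma|Q'|$ for $i\in Q'$. Here we use that adding rows to a matrix cannot decrease strengths. For the analysis only, we draw $s$ rows from each set $Q'$.

We apply Lemma~\ref{lem:sample} to $A'$ and $U^*$, with the pairs $(Q_t,N_t)$ for $t\geq1$ and the pairs $(Q',Q')$. A target from $Q_t$ is a stored row, and a target from $Q'$ lies in the row space of $C$. The matrix $U^*V^*$ differs from $A'$ in at most $(1+\alpha)\opt$ entries. Hence, with probability at least $1-\delta$, the matrix $U^*V$ differs from $A'$ in at most $(1+\alpha)^2\opt$ entries. It then differs from $A$ in at most $(1+4\alpha)\opt$ entries, which proves (ii).
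\end{proof}

\subsection{Algorithm without Span Oracle}
We replace the oracle by a recursion. A call with $R\neq\emptyset$ makes one recursive call after a pruning phase. If it has fewer than $k$ pivots, it makes another recursive call after a sampling phase, in which all $s+1$ draws are taken from $R$ instead of $N$. We call each root-to-leaf path a \emph{run}. We repeat the whole recursion $\lceil5c^{-k(s+1)}\rceil$ times independently.

\begin{lemma}\label{lem:branch}
The procedure takes $2^{\pke}nd$ time and produces at most $2^{\pke}(2+\log_2n)^k$ runs, each with its value of $\cost(B)$. With probability at least $1-\delta$, one of the runs is good.
\end{lemma}
\begin{proof}
Consider one recursion, and follow the path that takes at each node the type of phase chosen by the oracle. In a sampling phase on this path, each sequence of $s+1$ rows of $N$ is drawn with probability $|R|^{-(s+1)}\geq c^{s+1}|N|^{-(s+1)}$. The chains are drawn as before. So every run of Algorithm~\ref{alg:ideal} occurs on this path with at least $c^{k(s+1)}$ times its original probability. By Lemma~\ref{lem:good}, all repetitions fail with probability at most $\exp(-5(1-3\delta))<\delta$.

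A node with $R\neq\emptyset$ takes $\pke\cdot|R|d$ time, using linear-time selection for pruning. The value $\cost(B)$ is accumulated along the path as rows are removed. At most $\binom{x+t}{t}$ nodes are reached by $x$ pruning phases and $t$ sampling phases, and each of them has $|R|\leq n/2^x$. Thus the sum of $|R|$ over all nodes of one recursion is at most
\[
n\sum_{t=0}^k\sum_{x\geq0}\binom{x+t}{t}2^{-x}=n\sum_{t=0}^k2^{t+1}\leq2^{k+2}n .
\]
Every run has $x=\lfloor\log_2n\rfloor+1$ pruning phases, so one recursion has at most $\binom{x+k}{k}\leq(x+1)^k$ runs. Finally, the number of repetitions is $2^{\pke}$.
\end{proof}

\begin{theorem}\label{thm:finite}
Over $\F_q$, a matrix of rank at most $k$ and cost at most $(1+\epsilon)\opt$ can be found in $q^{\pke}nd\,(2+\log_2n)^k$ time with probability at least $1/2$.
\end{theorem}
\begin{proof}
For each run, we enumerate all decoders of size $m$ with targets as in (ii) and weights in $[m!]$. There are at most $((ks+q^k)\,q^k\,m!)^m=q^{\pke}$ of them. For each output $V$, we compute $U^\top=\Fit(A^\top,V^\top,\mathbf 1)$, and we return the product $UV$ of least cost. By Lemma~\ref{lem:branch} and Corollary~\ref{cor:fit}, this cost is at most $(1+\alpha)(1+4\alpha)\opt$ with probability at least $1-3\delta$.
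\end{proof}

\section{For Real, Complex, and Finite Fields}\label{sec:general}
In this section, $\F$ is $\R$, $\CC$, or $\F_q$. We handle the two infinite fields, and also remove the logarithmic factor from Theorem~\ref{thm:finite}.

\subsection{Solving Small Instances}
We regard the coefficient vectors of a decoder as unknowns. This follows the use of polynomial systems for guessing a sketch in~\cite{RSW}. The \emph{zero pattern} of a list of polynomials at a point is the set of those that vanish there. We need two known results.

\begin{fact}[\cite{RBG}]\label{fact:zero}
Over any field, $h$ polynomials of degree at most $D$ in $r$ variables have at most $\binom{hD+r}{r}$ zero patterns.
\end{fact}

\begin{fact}[{\cite[Chapter~13]{BPR}}]\label{fact:real}
Given $h$ real polynomials of degree at most $D\geq2$ in $r$ variables, one can compute with $(hD)^{O(r)}$ arithmetic operations a finite set of points of $\R^r$ that realizes every realizable sign vector of the polynomials. The coordinates of each point are given as rational functions of a specified real root $\xi$ of a univariate polynomial of degree $D^{O(r)}$.
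\end{fact}

An arithmetic operation or zero test on rational functions of $\xi$ takes $D^{O(r)}$ operations, by reduction modulo the defining polynomial and sign determination~\cite[Chapter~10]{BPR}. Fact~\ref{fact:real} gives a point for every zero pattern over $\R$. It does so over $\CC$ as well, after we separate real and imaginary parts. Over $\F_q$, we simply list all $q^r$ points.

A \emph{frame} is a choice of $m$ rows of $A$ as targets and of $m$ weights in $[m!]$. There are at most $(n\cdot m!)^m$ frames. Every matrix decoded from $A$ is given by a frame and a coefficient matrix $X\in\F^{m\times k}$. The \emph{loss vector} of $V$ is $(\dist_z(a_i,V))_{i\in[n]}$.

\begin{lemma}\label{lem:count}
Fix $z$. For each frame, one can compute in $(2nd)^{\pke}$ time a list of polynomials of degree at most $k(k+1)$ in the entries of $X$, whose zero pattern determines the loss vector of the output. The matrices decoded from $A$ have at most $(2nd)^{\pke}$ distinct loss vectors.
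\end{lemma}
\begin{proof}
There are at most $H=(mk+1)^k$ pairs $(I,J)$ with $I\subseteq[m]$, $J\subseteq[k]$ and $|I|=|J|$. Let $D_{I,J}=\det X_{I,J}$, where the empty determinant is one. By Cramer's rule, $P_j^{I,J}=D_{I,J}\,v_j^{I,J}$ is a vector of polynomials in $X$ of degree at most $k$. Our list consists of
\begin{enumerate}
\item all $D_{I,J}$;
\item all $x_\ell\cdot P_j^{I,J}-D_{I,J}(y_\ell)_j$;
\item for each $i\in[n]$, all minors of the matrix with $k+1$ rows whose columns are the vectors $(P_j^{I,J},\,D_{I,J}A_{ij})$, over all $j$, $I$, $J$.
\end{enumerate}
It has at most $H+mdH+n2^{k+1}(dH+1)^{k+1}$ members, of degree at most $k(k+1)$.

The zero pattern of the first two groups determines which pairs $(I,J)$ are available and which equations each $v_j^{I,J}$ violates. So it determines the pair selected for each column $j$. For the selected pair, the vector in the third group is a nonzero multiple of the $j$-th column of $V$ extended by $A_{ij}$. Thus the zero pattern determines, for every set $T$ of columns, whether appending $a_i$ to $V$ increases the rank on $T$. It does not if and only if $a_i$ agrees on $T$ with a vector in the row space of $V$. Finally, $\dist_z(a_i,V)$ is the minimum of $z([d]\setminus T)$ over these sets $T$.

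The bound on the number of loss vectors follows from Fact~\ref{fact:zero} with $r=mk$, summed over all frames.
\end{proof}

\begin{lemma}\label{lem:small}
For an $n\times d$ matrix with weights $w$ and $z$, a $(1+\alpha)$-approximate solution can be computed in $(2nd)^{\pke}$ time over $\R$ and $\CC$, and in $q^{mk}(2nd)^{\pke}$ time over $\F_q$.
\end{lemma}
\begin{proof}
For each frame, we compute matrices $X$ realizing all zero patterns in Lemma~\ref{lem:count}, and the corresponding outputs $V$. For each $V$, we compute an optimal $U$. For this we use the decoder of size $d$ whose targets are the columns of $A$, whose coefficient vectors are the columns of $V$, and whose weights are $z$. We return the best pair.

By Corollary~\ref{cor:fit}, applied to the left factor of an optimal weighted solution, some matrix decoded from $A$ is the right factor of a $(1+\alpha)$-approximate solution. We examine a matrix $V$ with the same loss vector. Since $\min_U\cost_{w,z}(UV)=\sum_iw_i\dist_z(a_i,V)$, it is equally good.
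\end{proof}

\subsection{Reducing the Number of Rows}
We now use the rough solution $B$ for sensitivity sampling~\cite{LS,FL}. Bounding sensitivities through an approximate solution follows Varadarajan and Xiao~\cite{VX}. Preserving the costs of only a restricted family of solutions is the idea of weak coresets~\cite{FMS}.

\begin{lemma}\label{lem:reduce}
Let $A,w,z$ and $0<\eta<1$ be given, together with a factored matrix $B$ of rank at most $k$, and let $\beta=\cost_{w,z}(B)$. Let $\mathcal V$ be a family of $k\times d$ matrices with at most $M$ distinct loss vectors. For $V\in\mathcal V$, let $f(V)=\sum_iw_i\dist_z(a_i,V)$.

Knowing only the bound $M$ and not $\mathcal V$, we can compute random weights $\hat w\geq0$ with $\E\hat w=w$ and at most $\ell=\mathrm{poly}(k/\eta)\log(2M)$ nonzero entries, in $k^{O(1)}nd+O(\ell\log(2n))$ time. With probability at least $1-2\delta$,
\[
\Bigl|\sum_i\hat w_i\dist_z(a_i,V)-f(V)\Bigr|\leq\eta\,(f(V)+\beta)\quad\text{for all }V\in\mathcal V.
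\]
\end{lemma}
\begin{proof}
We build a random chain of the left factor of $B$ with weights $w$. For $i\in Q_t$, let
\[
\sigma_i=\frac1{w([n])}+\frac{|a_i-b_i|_z}{\beta}+\frac{k}{\gamma w(Q_t)} .
\]
We omit the second term if $\beta=0$. For a row in no layer, we have $b_i=0$ and omit the third term. Then $\sigma=\sum_iw_i\sigma_i\leq2+k^2/\gamma$. We draw $\ell$ rows independently, choosing $i$ with probability $w_i\sigma_i/\sigma$. Each draw of $i$ adds $\sigma/(\ell\sigma_i)$ to $\hat w_i$. Clearly $\E\hat w=w$.

Assume that the event of Lemma~\ref{lem:chain}(a) holds. Fix $V$, and write $G=f(V)+\beta$ and $\varphi(b)=\dist_z(b,V)$. We claim that $\varphi(a_i)\leq\sigma_iG$ for all $i$.

By the triangle inequality, $\sum_iw_i\varphi(b_i)\leq G$. Let $i\in Q_t$. The rows $i'$ with $\varphi(b_{i'})>G/(\gamma w(Q_t))$ have total weight less than $\gamma w(Q_t)$, which is at most the strength of row $i$. By Lemma~\ref{lem:strength}(b), $b_i$ is a linear combination of at most $k$ rows of $B$ outside this set. The value of $\varphi$ at a linear combination is at most the sum of its values at the combined vectors, because scaling does not enlarge a support. So $\varphi(b_i)\leq kG/(\gamma w(Q_t))$. For a row in no layer, $\varphi(b_i)=0$. The claim follows from $\varphi(a_i)\leq|a_i-b_i|_z+\varphi(b_i)$ and $G\geq\beta$.

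Hence $\sum_i\hat w_i\varphi(a_i)$ is the average of $\ell$ independent variables with values in $[0,\sigma G]$ and mean $f(V)$. By Hoeffding's inequality, it deviates from $f(V)$ by more than $\eta G$ with probability at most $2\exp(-2\ell\eta^2/\sigma^2)$. This event depends on $V$ only through its loss vector. We take $\ell=\lceil(\sigma/\eta)^2\ln(2M/\delta)\rceil$ and apply the union bound.
\end{proof}

\subsection{Algorithm and Its Analysis}
Algorithm~\ref{alg:main} shrinks the rows, then the columns, and solves the resulting small instance. It then extends the solution by three calls to $\Fit$. The first two calls also ensure that the factors belong to the families whose costs the samples preserve. We use $A_S$ for the submatrix with rows $S$, and we apply Lemma~\ref{lem:reduce} with $\eta=\alpha\delta/\rho$.

\begin{algorithm}[ht]
\DontPrintSemicolon
$B\gets$ the matrix of least cost among the runs of Lemma~\ref{lem:branch}\;
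Apply Lemma~\ref{lem:reduce} to $A$ and $B$ with unit weights. Let $w$ be the resulting row weights and $S$ their support\;
Apply Lemma~\ref{lem:reduce} to $A_S^\top$ and $B_S^\top$, with unit weights on their rows and weights $w$ on their columns. Let $z$ be the resulting weights and $T\subseteq[d]$ their support\;
$K\gets$ the submatrix of $A$ with rows $S$ and columns $T$\;
$U_0V_0\gets$ the solution of Lemma~\ref{lem:small} for $K$ with weights $w,z$\;
$U_1^\top\gets\Fit(K^\top,V_0^\top,z)$\;
$V_1\gets\Fit(A_S,U_1,w)$\;
$U_2^\top\gets\Fit(A^\top,V_1^\top,\mathbf 1)$\;
\KwRet{$U_2V_1$}
\caption{\textsf{Low-Rank}$(A,k,\epsilon)$}\label{alg:main}
\end{algorithm}

In Line~2, the family $\mathcal V$ consists of $V^*$ and all matrices decoded from $A$. In Line~3, the family consists of the transposes of the members of $\mathcal U$, where $\mathcal U$ contains $U_S^*$ and every $U$ such that $U^\top$ is decoded from $A_S^\top$. Each family is fixed before the corresponding sample is drawn. By Lemma~\ref{lem:count}, we can take $M=(2nd)^{\pke}$ in both cases.

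\begin{lemma}\label{lem:factor}
With probability at least $1-12\delta$, we have $\cost(U_2V_1)\leq(1+O(\alpha))\opt$.
\end{lemma}
\begin{proof}
In this proof, $\cost_{w,\mathbf 1}$ refers to $A_S$ and $\cost_{w,z}$ refers to $K$. Define
\begin{align*}
\Phi(V)&=\min_U\cost(UV), & \Phi'(V)&=\min_U\cost_{w,\mathbf 1}(UV),\\
\Psi(U)&=\min_V\cost_{w,\mathbf 1}(UV), & \Psi'(U)&=\min_V\cost_{w,z}(UV).
\end{align*}
By Lemma~\ref{lem:branch}, $\cost(B)\leq\rho\,\opt$ except with probability $\delta$. Since $\E w=\mathbf 1$, Markov's inequality then gives $\cost_{w,\mathbf 1}(B_S)\leq\rho\,\opt/\delta$ except with probability $\delta$. The two uses of Lemma~\ref{lem:reduce} and the three uses of Corollary~\ref{cor:fit} fail with probability at most $2\delta$ each. Assume that none of these failures occurs. By the choice of $\eta$,
\begin{align}
|\Phi'(V)-\Phi(V)|&\leq\alpha(\Phi(V)+\opt)&&\text{for all }V\in\mathcal V,\label{eq:rows}\\
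|\Psi'(U)-\Psi(U)|&\leq\alpha(\Psi(U)+\opt)&&\text{for all }U\in\mathcal U.\label{eq:cols}
\end{align}
We write $x\lesssim y$ for $x\leq(1+O(\alpha))y+O(\alpha)\opt$, with absolute constants.

We first bound the cost of the small solution:
\[
\cost_{w,z}(U_0V_0)\lesssim\Psi'(U_S^*)\lesssim\Psi(U_S^*)\leq\Phi'(V^*)\lesssim\Phi(V^*)=\opt .
\]
The first step is Lemma~\ref{lem:small}, the second is~\eqref{eq:cols}, and the fourth is~\eqref{eq:rows}. The third holds because every row of $U^*$ is optimal for $V^*$, so that $\Phi'(V^*)=\cost_{w,\mathbf 1}(U_S^*V^*)$.

The rows of $K^\top$ are rows of $A_S^\top$, so $U_1\in\mathcal U$. By~\eqref{eq:cols} and Corollary~\ref{cor:fit},
\[
\Psi(U_1)\lesssim\Psi'(U_1)\leq\cost_{w,z}(U_1V_0)\lesssim\cost_{w,z}(U_0V_0).
\]
The rows of $A_S$ are rows of $A$, so $V_1\in\mathcal V$. By~\eqref{eq:rows} and Corollary~\ref{cor:fit},
\[
\cost(U_2V_1)\lesssim\Phi(V_1)\lesssim\Phi'(V_1)\leq\cost_{w,\mathbf 1}(U_1V_1)\lesssim\Psi(U_1).
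\]
The three chains of inequalities together prove the lemma.
\end{proof}

\begin{theorem}\label{thm:main}
Given $A\in\F^{n\times d}$, $k\geq1$ and $0<\epsilon<1$, a matrix of rank at most $k$ that differs from $A$ in at most $(1+\epsilon)\opt$ entries can be found with probability at least $1/2$. The number of arithmetic operations is $2^{\pke}nd$ for $\F\in\{\R,\CC\}$, and $q^{\pke}nd$ for $\F=\F_q$.
\end{theorem}
\begin{proof}
The approximation factor follows from Lemma~\ref{lem:factor} when $C_0$ is large enough. For the running time, we use $(\ln x)^p\leq p!\,x$ for $x\geq1$, which follows from the power series of the exponential function. It implies
\begin{equation}\label{eq:log}
\bigl(\pke\cdot\log(2nd)\bigr)^{\pke}\leq2^{\pke}nd .
\end{equation}
Line~1 takes $2^{\pke}nd$ time by Lemma~\ref{lem:branch}. Lines~2 and~3 each make $\pke\cdot\log(2nd)$ draws, which also bounds $|S|$ and $|T|$. By Lemmas~\ref{lem:small} and~\ref{lem:reduce} and by~\eqref{eq:log}, Lines~2--5 take $2^{\pke}nd$ time, with an additional factor $q^{mk}$ over $\F_q$.

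Lines~6--8 use $2^{\pke}(n+d)$ field operations. Over $\R$ and $\CC$, these are performed on rational functions of the single root $\xi$ that describes $V_0$. Its defining polynomial has degree $2^{\pke}$ by Fact~\ref{fact:real}, so each of them costs $2^{\pke}$ arithmetic operations.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABS} M.~R. Ackermann, J.~Bl\"omer, and C.~Sohler. Clustering for metric and nonmetric distance measures. \emph{ACM Trans. Algorithms}, 2010.
\bibitem{Ban} F.~Ban, V.~Bhattiprolu, K.~Bringmann, P.~Kolev, E.~Lee, and D.~P. Woodruff. A PTAS for $\ell_p$-low rank approximation. \emph{SODA}, 2019.
\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.
\bibitem{BenK} A.~A. Bencz\'ur and D.~R. Karger. Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time. \emph{STOC}, 1996.
\bibitem{BerK} P.~Berman and M.~Karpinski. Approximating minimum unsatisfiability of linear equations. \emph{SODA}, 2002.
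\bibitem{BKW} K.~Bringmann, P.~Kolev, and D.~P. Woodruff. Approximation algorithms for $\ell_0$-low rank approximation. \emph{NeurIPS}, 2017.
\bibitem{CLMW} E.~J. Cand\`es, X.~Li, Y.~Ma, and J.~Wright. Robust principal component analysis? \emph{J. ACM}, 2011.
\bibitem{CW} Q.~Cheng and D.~Wan. A deterministic reduction for the gap minimum distance problem. \emph{IEEE Trans. Inf. Theory}, 2012.
\bibitem{CO} K.~Cho and E.~Oh. Linear-time approximation scheme for $k$-means clustering of affine subspaces. arXiv preprint, June 2021.
\bibitem{CFG} V.~Cohen-Addad, C.~Fan, S.~Ghoshal, E.~Lee, A.~de~Mesmay, A.~Newman, and T.~C. Wang. A PTAS for $\ell_0$-low rank approximation: solving dense CSPs over reals. \emph{SODA}, 2024.
\bibitem{DHJWZ} C.~Dan, K.~A. Hansen, H.~Jiang, L.~Wang, and Y.~Zhou. Low rank approximation of binary matrices: column subset selection and generalizations. \emph{MFCS}, 2018.
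\bibitem{Eiben} E.~Eiben, F.~V. Fomin, P.~A. Golovach, W.~Lochet, F.~Panolan, and K.~Simonov. EPTAS for $k$-means clustering of affine subspaces. \emph{SODA}, 2021.
\bibitem{FL} D.~Feldman and M.~Langberg. A unified framework for approximating and clustering data. \emph{STOC}, 2011.
\bibitem{FMS} D.~Feldman, M.~Monemizadeh, and C.~Sohler. A PTAS for $k$-means clustering based on weak coresets. \emph{SoCG}, 2007.
\bibitem{FGLPS} F.~V. Fomin, P.~A. Golovach, D.~Lokshtanov, F.~Panolan, and S.~Saurabh. Approximation schemes for low-rank binary matrix approximation problems. \emph{ACM Trans. Algorithms}, 2020.
\bibitem{GV} N.~Gillis and S.~A. Vavasis. On the complexity of robust PCA and $\ell_1$-norm low-rank matrix approximation. \emph{Math. Oper. Res.}, 2018.
\bibitem{KPS} S.~Khanna, A.~Putterman, and M.~Sudan. Code sparsification and its applications. \emph{SODA}, 2024.
\bibitem{KSS} A.~Kumar, Y.~Sabharwal, and S.~Sen. Linear-time approximation schemes for clustering problems in any dimensions. \emph{J. ACM}, 2010.
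\bibitem{KPRW} R.~Kumar, R.~Panigrahy, A.~Rahimi, and D.~P. Woodruff. Faster algorithms for binary matrix factorization. \emph{ICML}, 2019.
\bibitem{LS} M.~Langberg and L.~J. Schulman. Universal $\epsilon$-approximators for integrals. \emph{SODA}, 2010.
\bibitem{LLS} Y.~Li, P.~M. Long, and A.~Srinivasan. Improved bounds on the sample complexity of learning. \emph{J. Comput. Syst. Sci.}, 2001.
\bibitem{RSW} I.~Razenshteyn, Z.~Song, and D.~P. Woodruff. Weighted low rank approximations with provable guarantees. \emph{STOC}, 2016.
\bibitem{RBG} L.~R\'onyai, L.~Babai, and M.~K. Ganapathy. On the number of zero-patterns of a sequence of polynomials. \emph{J. Amer. Math. Soc.}, 2001.
\bibitem{Val} L.~G. Valiant. Graph-theoretic arguments in low-level complexity. \emph{MFCS}, 1977.
\bibitem{VC} V.~N. Vapnik and A.~Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory Probab. Appl.}, 1971.
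\bibitem{VX} K.~Varadarajan and X.~Xiao. On the sensitivity of shape fitting problems. \emph{FSTTCS}, 2012.
\bibitem{VVWZ} A.~Velingker, M.~V\"otsch, D.~P. Woodruff, and S.~Zhou. Fast $(1+\epsilon)$-approximation algorithms for binary matrix factorization. \emph{ICML}, 2023.
\end{thebibliography}

\appendix
\section{Hardness Result}\label{apd}
The following consequence of known results is included for comparison with Theorem~\ref{thm:main}.

\begin{theorem}[\cite{CW,DHJWZ,GV}]
Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized $(1+\epsilon)$-approximation algorithm over $\F_2$ runs in time polynomial in $n$, $d$ and $1/\epsilon$ for $k=1$, or in time polynomial in $n$, $d$ and $k$ for a fixed $\epsilon>0$.
\end{theorem}
\begin{proof}
For $\epsilon<1/(nd)$, a $(1+\epsilon)$-approximate solution is optimal. Finding one is NP-hard for $k=1$~\cite{GV,DHJWZ}.

For the second claim, we use the standard relation between rigidity and minimum distance. Let the $k+1$ rows of $A$ be a basis of a binary linear code. If $A-E$ has rank at most $k$, then $xA=xE$ for some $x\neq0$, so $E$ has at least $|xA|$ nonzero entries. Conversely, if $x_i=1$, subtracting $xA$ from the $i$-th row lowers the rank and changes $|xA|$ entries. Hence $\opt$ is the minimum distance of the code, which is NP-hard to approximate within any constant factor~\cite{CW}.
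\end{proof}

\end{document}
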